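\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\spn}{\mathsf{span}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Explicit tensors of rank $5n-o(n)$ from monotone expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an explicit $[D]\times[n]\times[n]$-tensor of rank at least $(4-\eps)n$, where $D$ depends only on $\eps$, and an explicit $[n]\times[n]\times[n]$-tensor of rank at least $5n-o(n)$. The entries are zeros and ones, and the bounds hold over every field. Over general fields the best previous constants were $2$ and $3$, respectively. We derive the bounds from a strengthening of dimension expansion, which we obtain from monotone expanders.
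\end{abstract}

\section{Overview}

Let $\F$ be a field. The rank $R(T)$ of an $(n_1,n_2,n_3)$-tensor $T\in\F^{n_1}\otimes\F^{n_2}\otimes\F^{n_3}$ is the least number of tensors $x\otimes y\otimes z$ that add up to $T$. For a family $\cA$ of $D$ matrices of size $n\times n$, we write $T^{\cA}$ for the $(D,n,n)$-tensor having these matrices as its slices. We will use the standard fact that $R(T^{\cA})$ is the least number of rank-one matrices whose span contains $\cA$. A sequence of tensors is {\em explicit} if its $n$'th member can be written down deterministically in time $\poly(n)$. Most $(n,n,n)$-tensors have rank $\Omega(n^2)$, but no explicit sequence is known to have super-linear rank. Such a sequence would give a super-linear lower bound for arithmetic circuits computing a cubic polynomial \cite{Str73}.

Alexeev, Forbes and Tsimerman \cite{AFT11} gave explicit $(n,n,n)$-tensors of rank $3n-\Theta(\log n)$ over every field.\footnote{Over $\F_2$ there is also a bound of $3.52n$ for polynomial multiplication, which is a $(2n-1,n,n)$-tensor \cite{BD80}.} For border rank over the complex numbers, the bound $2.02n$ of Landsberg and Micha{\l}ek \cite{LM25} was recently raised to $3n-o(n)$ by Lovitz \cite{Lov26}. He asks for explicit tensors whose border rank, or even whose rank, exceeds $3n$. Neither of the two standard tools can certify this. The substitution method gives at most $n_1+n_2+n_3$, and linear flattenings give at most $2n-1$ \cite{Lov26}.

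With a constant number of slices, the corresponding threshold is $2n$. Our starting point is a theorem of Dvir \cite{Dvi25}. Call $\cA$ {\em $(s,t)$-dimension-spreading} if the images under $\cA$ of any subspace of dimension at least $s$ span at least $t$ dimensions. Dvir showed that $T^{\cA}$ then has rank at least $n+t-s$, and likewise border rank over the real or complex numbers. Using the monotone expanders of Bourgain and Yehudayoff \cite{BY13}, he obtained explicit $(\poly(1/\eps),n,n)$-tensors of rank at least $(2-\eps)n$.

We double this bound on the rank. To do so, we ask that $\cA$ keep spreading when it acts on several copies of $\F^n$ at once. For a vector space $V$ and a subspace $U\subset V\otimes\F^n$, let
$$\cA(U)=\sum_{A\in\cA}(I\otimes A)(U).$$
Subspaces of the form $S\otimes\F^n$ never grow, and we require that they be essentially the only obstruction. For two subspaces, write $U\subset_e W$ if $\dim(U)-\dim(U\cap W)\le e$.

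\begin{define}[completely spreading]
A family $\cA$ of $n\times n$ matrices is {\em $(s,\eta)$-completely spreading} if, for every vector space $V$ with $\dim(V)\le s$ and every subspace $U\subset V\otimes\F^n$, there is a subspace $S\subset V$ with
$$U\ \subset_{\eta n}\ S\otimes\F^n\ \subset_{\eta n}\ \cA(U).$$
\end{define}

For $s=1$ this says that subspaces of dimension greater than $\eta n$ spread to dimension at least $(1-\eta)n$, which is Dvir's condition. We also change the tensor. The {\em blow-up} of $\cA$ is the family of $kn\times kn$ matrices
$$\cA^{[k]}=\{e_ie_j^T\otimes A \;:\; i,j\in[k],\ A\in\cA\}.$$
Its members are the $k\times k$ block matrices that have a matrix from $\cA$ in one block and zeros elsewhere.

\begin{thm}\label{thm-main}
For every $0<\eps<1$ there are $s,\eta,k$, with $s,1/\eta\le 2^{O(1/\eps)}$ and $k\le 2^{2^{O(1/\eps)}}$, such that the following holds over every algebraically closed field. If $\cA$ is an $(s,\eta)$-completely spreading family of $n\times n$ matrices, then
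$$R\left(T^{\cA^{[k]}}\right)\ge(4-\eps)kn.$$
\end{thm}

The proof is in Section~\ref{sec-mainproof} and has two parts. The blow-up has many low-rank slices. Restricting to a large subspace on which a few generic ones vanish creates linear relations among the rank-one matrices of any decomposition. We then use these relations and the Koszul complex to show that the decomposition must be twice as long as Dvir's bound requires.

In Section~\ref{sec-construct} we build completely spreading families of constant size over all fields, by adding dilations to a monotone expander. This gives the following two corollaries.

\begin{cor}\label{cor-four}
For every $0<\eps<1$ there is $D=2^{2^{O(1/\eps)}}$ such that, for all $n\ge D$, one can construct in time $\poly(n)$ a $(D,n,n)$-tensor with entries in $\{0,1\}$ whose rank over every field is at least $(4-\eps)n$.
\end{cor}

\begin{cor}\label{cor-five}
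There is an explicit sequence of $(n,n,n)$-tensors with entries in $\{0,1\}$ whose rank over every field is at least $5n-O(n/\log\log n)$.
\end{cor}

Corollary~\ref{cor-five} answers the question of \cite{Lov26} for rank. We do not improve the known bounds on border rank, since the relations we use need not survive a perturbation of the tensor. We also do not reach super-linear rank. The remark at the end of Section~\ref{sec-mainproof} explains why the argument stops at $4$.

\section{Proof of Theorem~\ref{thm-main}}\label{sec-mainproof}

In this section $\F$ is algebraically closed. We prove the bound $(4-2\eps)kn$, which gives the theorem after halving $\eps$. Set
$$m=\lceil 8/\eps\rceil,\qquad s=2^m,\qquad \eta=\frac{\eps}{16s^2},\qquad K=s^{3s},$$
$$M=\lceil 8K/\eta\rceil+K+1,\qquad k=\lceil 4M/\eps\rceil,\qquad N=(k-M)n.$$
We will pass from $\cA^{[k]}$ to the slightly smaller family $\cB=\cA^{[k-M]}$, whose matrices have size $N\times N$.

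\begin{claim}\label{cla-blowup}
$\cB$ is $(s,\eta)$-completely spreading.
\end{claim}
\begin{proof}
View $V\otimes\F^N$ as a direct sum of $k-M$ copies of $V\otimes\F^n$. Given a subspace $U$, let $\hat U\subset V\otimes\F^n$ be the sum of its projections to these copies. Then $U\subset\hat U^{\oplus(k-M)}$ and $\cB(U)=\cA(\hat U)^{\oplus(k-M)}$. So the subspace $S$ that works for $\hat U$ also works for $U$, with both errors multiplied by at most $k-M$.
\end{proof}

A {\em relation} among $N\times N$ matrices $E_1,\ldots,E_r$ is a vector $y\in\F^r$ with $\sum_\ell y_\ell E_\ell=0$. We call a linear space $Y$ of relations {\em rich} if, for every $J\subset[r]$ with $|J|>\eta N$, the projection of $Y$ to $\F^J$ has dimension greater than $K$. The two parts of the proof are the following lemmas.

\begin{lem}\label{lem-relations}
If $R(T^{\cA^{[k]}})=r\le 4kn$, then $\cB$ lies in the span of a list of at most $r$ matrices of rank at most one that has a rich space of relations.
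\end{lem}

\begin{lem}\label{lem-double}
If an $(s,\eta)$-completely spreading family $\cB$ of $N\times N$ matrices lies in the span of matrices $E_1,\ldots,E_r$ of rank at most one that have a rich space of relations, then $r>(4-\eps)N$.
\end{lem}

Since $(4-\eps)N\ge(4-\eps)kn-4Mn\ge(4-2\eps)kn$, the theorem follows from Claim~\ref{cla-blowup} and these two lemmas.

\paragraph{Proof of Lemma~\ref{lem-relations}:}
Let $L=\spn(\cA^{[k]})$, and let $E_1,\ldots,E_r$ be rank-one matrices whose span contains $L$. They are linearly independent because $r$ is minimal, so each $X\in L$ has a unique expansion $X=\sum_\ell\lambda_\ell(X)E_\ell$. For $J\subset[r]$ let $\lambda_J=(\lambda_\ell)_{\ell\in J}:L\to\F^J$ and $\rho(J)=\dim\lambda_J(L)$.

The space $L$ is spanned by the matrices $xz^T\otimes A$ with $x,z\in\F^k$ and $A\in\spn(\cA)$. Choose $M$ such matrices $X_i=x_iz_i^T\otimes A_i$ whose span $L_0$ satisfies
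\begin{equation}\label{eq-generic}
\dim\lambda_J(L_0)=\min\{M,\rho(J)\}\qquad\text{for all } J\subset[r].
\end{equation}
This is possible because, for each of the finitely many $J$, the condition defines a nonempty Zariski open subset of the affine space of parameters $(x_i,z_i,A_i)_{i\in[M]}$.

Let $Q$ be a $k\times(k-M)$ matrix of full rank with $z_i^TQ=0$ for all $i$, and let $P$ be any $(k-M)\times k$ matrix of full rank. The linear map
$$\Phi(X)=(P\otimes I)X(Q\otimes I)$$
does not increase rank, vanishes on $L_0$, and maps $L$ onto $\spn(\cB)$.

Next we discard some indices. Let $H\subset[r]$ maximize $K|H|-\eta N\rho(H)$. Comparing $H$ with the empty set and using $r\le 4kn\le 8N$ gives
\begin{equation}\label{eq-H}
\rho(H)\le 8K/\eta<M-K.
\end{equation}
If $J$ is disjoint from $H$ and $|J|>\eta N$, then comparing $H$ with $H\cup J$ gives
\begin{equation}\label{eq-HJ}
\rho(H\cup J)-\rho(H)>K.
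\end{equation}
Our list consists of the matrices $\Phi(E_\ell)$ with $\ell\notin H$.

By (\ref{eq-generic}) and (\ref{eq-H}) we have $\lambda_H(L_0)=\lambda_H(L)$. So for each $X\in L$ there is $X_0\in L_0$ with $\lambda_H(X-X_0)=0$, and then
$$\Phi(X)=\Phi(X-X_0)=\sum_{\ell\notin H}\lambda_\ell(X-X_0)\Phi(E_\ell).$$
Thus the span of the list contains $\cB$. Since $\Phi$ vanishes on $L_0$, the space
$$Y=\{(\lambda_\ell(X))_{\ell\notin H}\;:\;X\in L_0,\ \lambda_H(X)=0\}$$
consists of relations among the matrices in the list. Its projection to $\F^J$ has dimension $\dim\lambda_{H\cup J}(L_0)-\dim\lambda_H(L_0)$. By (\ref{eq-generic}), (\ref{eq-H}) and (\ref{eq-HJ}), this exceeds $K$ whenever $|J|>\eta N$. Hence $Y$ is rich. \qed

\paragraph{Proof of Lemma~\ref{lem-double}:}
Assume that $r\le(4-\eps)N$. Let $Y$ be the rich space of relations, and write $E_\ell=b_\ell a_\ell^T$ with $a_\ell,b_\ell\in\F^N$.

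We work with the exterior powers $\Lambda^p=\Lambda^p(\F^m)$, as in the Koszul flattenings of Landsberg and Ottaviani \cite{LO15}. Each has dimension at most $s$, and the wedge product $\Lambda^p\times\Lambda^{m-p}\to\Lambda^m\cong\F$ is a perfect pairing. For $0\ne\omega\in\F^m$, the map $\alpha\mapsto\omega\wedge\alpha$ on $\Lambda^p$ has rank $\binom{m-1}{p}$ and kernel $\omega\wedge\Lambda^{p-1}$, where $\Lambda^{-1}=0$.

For $x\in\Lambda^p\otimes\F^N$ and $a\in\F^N$, write $a(x)=(I\otimes a^T)x\in\Lambda^p$. A tuple of relations $\phi=(y^1,\ldots,y^m)\in Y^m$ attaches to each index $\ell$ the vector $\omega_\ell=(y^1_\ell,\ldots,y^m_\ell)\in\F^m$. Define
\begin{align*}
\Gamma_p(\phi)&=\{x\in\Lambda^p\otimes\F^N\;:\;\omega_\ell\wedge a_\ell(x)=0\text{ for all }\ell\},\\
\Delta_p(\phi)&=\{z\in\Lambda^p\otimes\F^N\;:\;\omega_\ell\wedge b_\ell(z)=0\text{ for all }\ell\}.
\end{align*}
These are kernels of matrices that depend linearly on $\phi$. In particular, a lower bound on the dimension of either one is a Zariski closed condition on $\phi$.

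\begin{claim}\label{cla-large}
There is $0\le p\le m$ such that, for all $\phi\in Y^m$, both $\Gamma_p(\phi)$ and $\Delta_{m-p}(\phi)$ have dimension at least $\eps N/4$.
\end{claim}
\begin{proof}
Fix $\phi$ and $0\le p\le m-1$, and let $p'=m-1-p$. Consider the bilinear form
$$(\alpha,\beta)\mapsto\sum_{\ell=1}^r\omega_\ell\wedge\alpha_\ell\wedge\beta_\ell$$
on $(\Lambda^p)^r\times(\Lambda^{p'})^r$. Its rank is at most $r\binom{m-1}{p}$. It vanishes whenever $\alpha=(a_\ell(x))_\ell$ and $\beta=(b_\ell(z))_\ell$. Indeed, for $x=\alpha_0\otimes u$ and $z=\beta_0\otimes w$ its value is
$$\sum_{i=1}^m (e_i\wedge\alpha_0\wedge\beta_0)\cdot w^T\Big(\sum_\ell y^i_\ell E_\ell\Big)u=0.$$
The tuple $(a_\ell(x))_\ell$ is in the left kernel of the form exactly when $x\in\Gamma_p(\phi)$. Similarly, $(b_\ell(z))_\ell$ is in the right kernel exactly when $z\in\Delta_{p'}(\phi)$. After dividing by the two kernels we have two orthogonal subspaces of a perfect pairing, and so
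$$\left(\binom mp N-\dim\Gamma_p(\phi)\right)+\left(\binom m{p+1}N-\dim\Delta_{p'}(\phi)\right)\le r\binom{m-1}{p}.$$
On the other hand,
$$\frac{\binom mp+\binom m{p+1}}{\binom{m-1}p}=\frac m{m-p}+\frac m{p+1}\ge\frac{4m}{m+1}\ge 4-\frac\eps2.$$
Therefore $\dim\Gamma_p(\phi)+\dim\Delta_{p'}(\phi)\ge\eps N/2$.

It follows that the closed sets $\{\dim\Gamma_p\ge\eps N/4\}$ and $\{\dim\Delta_{m-1-p}\ge\eps N/4\}$ cover $Y^m$. As $Y^m$ is irreducible, one of them is all of $Y^m$. Note that $\Gamma_m$ and $\Delta_m$ always have dimension $N$. Now let $p$ be the least index for which $\dim\Gamma_p\ge\eps N/4$ everywhere. If $p=0$ we are done. Otherwise, the dichotomy for $p-1$ shows that $\dim\Delta_{m-p}\ge\eps N/4$ everywhere.
\end{proof}

We fix this $p$ from now on. Call $\phi$ {\em good} if $\omega_\ell=0$ for at most $\eta N$ indices $\ell$. Since $Y$ is rich, the tuples that are not good form a finite union of subspaces of $Y^m$, each of codimension greater than $K$. The next claim is the analog of Dvir's argument, and is where we use spreading.

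\begin{claim}\label{cla-proper}
If $\phi$ is good, there is a proper subspace $S_\phi\subsetneq\Lambda^p$ with $\Gamma_p(\phi)\subset_{2s\eta N}S_\phi\otimes\F^N$.
\end{claim}
\begin{proof}
Let $U$ be the space of those $x\in\Gamma_p(\phi)$ with $a_\ell(x)=0$ whenever $\omega_\ell=0$. It has codimension at most $s\eta N$ in $\Gamma_p(\phi)$. Under the natural perfect pairing of $\Lambda^p\otimes\F^N$ with $\Lambda^{m-p}\otimes\F^N$ we have
$$\langle (I\otimes E_\ell)x,z\rangle=a_\ell(x)\wedge b_\ell(z).$$
This is zero for $x\in U$ and $z\in\Delta_{m-p}(\phi)$: if $\omega_\ell=0$ the first factor vanishes, and otherwise both factors are multiples of $\omega_\ell$. Hence $\cB(U)$ is orthogonal to $\Delta_{m-p}(\phi)$, and so it has codimension at least $\eps N/4>\eta N$ in $\Lambda^p\otimes\F^N$.

Choose $S_\phi$ with $U\subset_{\eta N}S_\phi\otimes\F^N\subset_{\eta N}\cB(U)$. The second inclusion shows that $S_\phi\ne\Lambda^p$. The first gives the claim, since $(s+1)\eta N\le 2s\eta N$.
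\end{proof}

A single $\phi$ does not yet give a contradiction. We will get one by varying $\phi$, forcing a large part of $\Gamma_p(\phi)$ into smaller and smaller subspaces. For a subspace $S\subset\Lambda^p$ and a number $t$, define the closed set
$$Z(S,t)=\{\phi\in Y^m\;:\;\dim\big(\Gamma_p(\phi)\cap(S\otimes\F^N)\big)\ge t\}.$$
The group $\GL_m(\F)$ acts on $Y^m=\F^m\otimes Y$ and on $\Lambda^p$. An element $g$ replaces each $\omega_\ell$ by $g\omega_\ell$, so $\Gamma_p(g\phi)=(g\otimes I)\Gamma_p(\phi)$ and
\begin{equation}\label{eq-equivariant}
gZ(S,t)=Z(gS,t).
\end{equation}
Taking $g$ scalar shows that $Z(S,t)$ is a cone. Thus each of its irreducible components contains the origin. Let $d=\dim\Lambda^p\le s$ and $t_i=\eps N/4-2is\eta N$.

\begin{claim}\label{cla-descent}
For each $0\le i\le d$ there is a subspace $S\subset\Lambda^p$ of codimension $i$ such that $Z(S,t_i)$ is nonempty and has codimension at most $s^{3i}$ in $Y^m$.
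\end{claim}
\begin{proof}
The case $i=0$ is Claim~\ref{cla-large}. Suppose $S$ works for some $i<d$, and let $Z_0$ be a component of $Z(S,t_i)$ of codimension at most $s^{3i}$. The representation $\Lambda^p$ of $\GL_m(\F)$ is irreducible in every characteristic, and $S\ne0$. So there are $g_1,\ldots,g_d$ with $\sum_j g_jS=\Lambda^p$. The intersection $\bigcap_j g_jZ_0$ contains the origin. Let $Z_1$ be one of its irreducible components. By the affine dimension theorem \cite[Proposition I.7.1]{Har77}, the codimension of $Z_1$ is at most the sum of the codimensions of the sets $g_jZ_0$, hence at most $s^{3i+1}\le K$. In particular, the good tuples are dense in $Z_1$.

Let $\phi\in Z_1$ be good. Since $S_\phi$ is proper, there is $j$ with $g_jS\not\subset S_\phi$. Then $g_jS\cap S_\phi$ is contained in some subspace $S'$ of codimension $i+1$. By (\ref{eq-equivariant}) we have $\phi\in Z(g_jS,t_i)$, and Claim~\ref{cla-proper} then gives $\phi\in Z(S',t_{i+1})$.

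Let $G$ be the Grassmannian of subspaces of codimension $i+1$ in $\Lambda^p$, and consider the closed set
$$\{(\phi,S')\in Y^m\times G\;:\;\phi\in Z(S',t_{i+1})\}.$$
Its projection to $Y^m$ contains a dense subset of $Z_1$, so its dimension is at least $\dim Z_1$. Since $\dim G\le s^2$, it has a nonempty fiber over $G$ of dimension at least $\dim Z_1-s^2$. This fiber is a set $Z(S',t_{i+1})$ of codimension at most $s^{3i+1}+s^2\le s^{3i+3}$.
\end{proof}

For $i=d$, the claim says that $Z(0,t_d)$ is nonempty. This is impossible, because $t_d\ge\eps N/4-2s^2\eta N=\eps N/8>0$. Lemma~\ref{lem-double} follows, and with it Theorem~\ref{thm-main}. \qed

\paragraph{Remark on the constant $4$:}
Suppose $\cB$ lies in the span of $r$ rank-one matrices. Listing each of them twice gives $2r$ matrices, and the obvious relations form a rich space once $\eta N\ge 2K$. So a constant larger than $4$ in Lemma~\ref{lem-double} would give a constant larger than $2$ for the rank of every completely spreading family, with no blow-up. We do not know how to prove such a bound.

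\section{Constructing completely spreading maps}\label{sec-construct}

Here $\F$ is arbitrary, and the coordinates of $\F^n$ are indexed by $\Omega=\{0,\ldots,n-1\}$. A {\em monotone map} is a strictly increasing function $f$ from a subset $\dom f\subset\Omega$ to $\Omega$. Its matrix $A_f$ is given by $A_fe_j=e_{f(j)}$ for $j\in\dom f$, and $A_fe_j=0$ otherwise. Compositions and inverses of monotone maps are monotone. We identify a family $\cG$ of monotone maps with the family of their matrices. We write $\cG^{(t)}$ for the list of all $|\cG|^t$ compositions of $t$ members, and $\cG(P)=\bigcup_{f\in\cG}f(P\cap\dom f)$ for $P\subset\Omega$.

\begin{thm}[Bourgain and Yehudayoff \cite{BY13}]\label{thm-BY}
There are absolute constants $d_0$ and $\tau>0$ such that, for every sufficiently large $n$, there is an explicit family $\cG$ of $d_0$ monotone maps with $|\cG(P)|\ge(1+\tau)|P|$ for all $P\subset\Omega$ of size at most $n/2$.
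\end{thm}

Fix $\gamma<1/5$ with $1/\gamma$ a positive integer. Add to $\cG$ the identity and the inverses of its members. Let $t$ be the least integer with $(1+\tau)^t\gamma>1/2$, and let $\cM=\cG^{(2t)}$. This family contains the identity and is closed under inverses. Its size $h=\poly(1/\gamma)$ does not depend on $n$. Moreover,
\begin{equation}\label{eq-spread}
|P|\ge\gamma n\quad\implies\quad|\cM(P)|\ge(1-\gamma)n.
\end{equation}
Indeed, otherwise $\cG^{(t)}(P)$ and $\cG^{(t)}(\Omega\setminus\cM(P))$ would be disjoint sets, each of size greater than $n/2$.

Let $C=4h/\gamma$ and $q=2C$, and assume that $q$ divides $n$. For $0\le a,b<q$ define the {\em dilation}
$$f_{a,b}(an/q+i)=qi+b,\qquad 0\le i<n/q.$$
It stretches the $a$'th block of $n/q$ consecutive indices onto the residue class of $b$ modulo $q$. Let $\Sigma$ consist of $\cM$ and these $q^2$ dilations.

\begin{lem}\label{lem-invariant}
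Let $\dim(V)\le s$ and $e=\gamma n/q$. If a subspace $W\subset V\otimes\F^n$ satisfies $\dim\Sigma(W)\le\dim W+e$, then there is a subspace $S\subset V$ such that $W\cap(S\otimes\F^n)$ has codimension at most $3s\gamma n$ both in $W$ and in $S\otimes\F^n$.
\end{lem}

As in \cite{DS11,DW10}, the proof follows leading indices. Expansion will show that the leading coefficients of $W$ mostly form a single subspace $S$. The dilations will extend this from the leading coefficient to longer and longer runs of coefficients below it.

\begin{proof}
Write vectors of $V\otimes\F^n$ as $w=\sum_j w_j\otimes e_j$ with $w_j\in V$. The {\em leading index} of $w\ne0$ is the largest $j$ with $w_j\neq0$, and then $w_j$ is its {\em leading coefficient}. We abbreviate $(I\otimes A_f)w$ to $A_fw$. If the leading index $j$ of $w$ is in $\dom f$, then $A_fw$ has leading index $f(j)$ and the same leading coefficient.

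For $f\in\Sigma$, the subspace $\{w\in W: A_fw\in W\}$ has codimension at most $e$ in $W$. We will use this in the following form.
\begin{itemize}
\item[$(*)$] Let $f\in\Sigma$ and let $J\subset\Omega$ with $|J|>e$. For each $j\in J$ let $w^j\in W$ have leading index $j$. Then there are $j\in J$ and a vector $w=w^j+\sum_{i\in J,\,i<j}c_iw^i$ with $A_fw\in W$.
\end{itemize}

\medskip\noindent{\em Step 1: finding $S$.}
Let $W_j=\{w_j: w\in W,\ w_i=0\text{ for all }i>j\}$. This is a subspace of $V$, and $\dim W=\sum_j\dim W_j$. For each $f\in\cM$ we have $W_j\subset W_{f(j)}$ for all but at most $e$ indices $j\in\dom f$. Otherwise we could apply $(*)$ to vectors $w^j$ with leading coefficients in $W_j\setminus W_{f(j)}$ and get a contradiction. The same holds for $f^{-1}$. So, outside a set of at most $2he\le\gamma n$ indices $j$, we have $W_j=W_{f(j)}$ for every $f\in\cM$ defined at $j$.

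Consider the level sets of the function $j\mapsto W_j$. By the previous paragraph and (\ref{eq-spread}), any union of level sets of size at least $2\gamma n$ has size at least $(1-\gamma)n$. A minimal such union is a single level set, since otherwise it would split into two parts of total size less than $4\gamma n<(1-\gamma)n$. Hence there is a subspace $S$ with $W_j=S$ for at least $(1-\gamma)n$ indices $j$. In particular,
\begin{equation}\label{eq-dimW}
\dim W\le n\dim S+s\gamma n.
\end{equation}

\medskip\noindent{\em Step 2: runs of coefficients.}
Fix $0\ne\xi\in S$. For an integer $v\ge1$, call $w\in W$ a {\em $v$-witness for $j$} if it has leading index $j$ and leading coefficient $\xi$, and $w_i\in\F\xi$ for all $i>j-v$. Let $R_v\subset\Omega$ be the set of indices that have a $v$-witness. These sets decrease with $v$, and $|R_1|\ge(1-\gamma)n$. They behave as follows under $\Sigma$.
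\begin{itemize}
\item[$(**)$] Let $f\in\Sigma$, $J\subset R_v\cap\dom f$ and $v'\ge1$. Suppose that $f(j)-f(i)\ge v'$ whenever $j\in J$, $i\in\dom f$ and $i\le j-v$. Then $f(j)\in R_{v'}$ for all but at most $e$ indices $j\in J$.
\end{itemize}
To see this, suppose that more than $e$ indices fail, and apply $(*)$ to their $v$-witnesses. Adding multiples of $v$-witnesses for smaller indices to a $v$-witness for $j$ gives another $v$-witness for $j$. So some failing $j$ has a $v$-witness $w$ with $A_fw\in W$. The coefficients of $A_fw$ that are not in $\F\xi$ sit at positions $f(i)$ with $i\le j-v$, and these are at most $f(j)-v'$. Thus $A_fw$ is a $v'$-witness for $f(j)$, a contradiction.

\medskip\noindent{\em Step 3: doubling the length of a run.}
We show that, for $1\le v\le n$,
\begin{equation}\label{eq-doubling}
|R_v|\ge2\gamma n\quad\implies\quad|R_{2v}|\ge(1-2\gamma)n.
\end{equation}
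Let $u=\lceil v/C\rceil$. For $f\in\cM$, call $j\in\dom f$ {\em sparse} if the interval $(j-v,j]$ contains fewer than $v/C$ elements of $\dom f$. Cut $\Omega$ into at most $2n/v$ intervals of length at most $v$. In each of them, the $i$'th element of $\dom f$ can be sparse only if $i<v/C$. So $f$ has at most $2n/C$ sparse indices. If $j\in\dom f$ is not sparse, then $f(j)-f(i)\ge u$ for all $i\in\dom f$ with $i\le j-v$, because $f$ is strictly increasing.

By $(**)$, we can therefore remove at most $h(2n/C+e)\le\gamma n$ indices from $R_v$ to get a set $P$ with $\cM(P)\subset R_u$. As $|P|\ge\gamma n$, (\ref{eq-spread}) gives $|R_u|\ge(1-\gamma)n$. Choose $a$ such that the $a$'th block contains at least $(1-\gamma)n/q$ elements of $R_u$. By $(**)$, each dilation $f_{a,b}$ sends all but at most $e$ of these elements into $R_{qu}$. The images for different $b$ are disjoint, so
$$|R_{qu}|\ge(1-\gamma)n-qe=(1-2\gamma)n.$$
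Since $qu\ge2v$, this proves (\ref{eq-doubling}).

\medskip
We have $1-2\gamma\ge2\gamma$, so we can iterate (\ref{eq-doubling}), starting at $v=1$, to get $|R_v|\ge(1-2\gamma)n$ for some $v>n$. For such $v$, all $v$-witnesses lie in $\xi\otimes\F^n$. Hence $\dim(W\cap(\xi\otimes\F^n))\ge(1-2\gamma)n$. Letting $\xi$ run over a basis of $S$ gives
$$\dim\big(W\cap(S\otimes\F^n)\big)\ge n\dim S-2s\gamma n.$$
Together with (\ref{eq-dimW}), this proves the lemma.
\end{proof}

\begin{lem}\label{lem-words}
The family $\cA=\Sigma^{(sq/\gamma)}$ is $(s,3s\gamma)$-completely spreading over every field.
\end{lem}
\begin{proof}
Let $U\subset V\otimes\F^n$ with $\dim(V)\le s$. Since $\Sigma$ contains the identity, we have a chain
$$U\subset\Sigma(U)\subset\Sigma^{(2)}(U)\subset\cdots\subset\cA(U).$$
It has $sq/\gamma$ steps and lies in a space of dimension at most $sn$. So in some step $W\subset\Sigma(W)$ the dimension grows by at most $\gamma n/q$. Lemma~\ref{lem-invariant} gives $S$ with $W\subset_{3s\gamma n}S\otimes\F^n\subset_{3s\gamma n}W$. As $U\subset W\subset\cA(U)$, this $S$ is as required.
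\end{proof}

\paragraph{Proof of Corollary~\ref{cor-four}:}
Take $s,\eta,k$ from Theorem~\ref{thm-main} applied with $\eps/2$, and let $\gamma=1/\lceil 3s/\eta\rceil$. Then $q$ and $|\Sigma|$ are at most $2^{O(1/\eps)}$. Let $n'=q\lfloor n/(kq)\rfloor$, and let $\cA$ be the family of $n'\times n'$ matrices from Lemma~\ref{lem-words}. Its members are matrices of monotone maps, so their entries are zeros and ones. We can choose $D=2^{2^{O(1/\eps)}}$ such that $D\ge k^2|\cA|$, $D\ge8kq/\eps$, and $n'$ is large enough for Theorem~\ref{thm-BY} whenever $n\ge D$.

Pad $T^{\cA^{[k]}}$ with zeros to a $(D,n,n)$-tensor. Listing all the compositions takes time $\poly(n,D)=\poly(n)$. The rank over $\F$ is at least the rank over its algebraic closure. By Theorem~\ref{thm-main}, the latter is at least
$$(4-\eps/2)kn'\ge(4-\eps/2)(n-kq)\ge(4-\eps)n,$$
as claimed. \qed

\paragraph{Proof of Corollary~\ref{cor-five}:}
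We add slices as in \cite{AFT11}. Let $\eps=c/\log\log n$, where the constant $c$ is large enough that $D\le\sqrt n$ in Corollary~\ref{cor-four} for all large $n$. Let $T$ be the $(D,n-1,n-1)$-tensor from that corollary. Add a zero row and a zero column to each slice. Then add $n-D$ new slices, each with a single one in the last row, in distinct columns. This gives an explicit $(n,n,n)$-tensor $T'$.

Take $R(T')$ rank-one matrices whose span contains the slices of $T'$. Deleting the last row and column is a linear map on this span, and its kernel contains the $n-D$ new slices. So its image has dimension at most $R(T')-(n-D)$. The image contains the slices of $T$ and has a basis of rank-one matrices. Therefore
$$R(T')\ge R(T)+n-D\ge(4-\eps)(n-1)+n-\sqrt n,$$
which is $5n-O(n/\log\log n)$. \qed

\end{document}
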